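\documentclass[12pt]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[shortlabels]{enumitem}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{ques}[theorem]{Question}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\bi}{\mathrm{i}}
\newcommand{\dd}{\mathrm{d}}
\newcommand{\vp}{\varphi}

\title[Divergence for the fractional Schr\"odinger equation]{Divergence above Carleson's exponent for the fractional Schr\"odinger equation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
For every $a>1$, $n\geq2$ and $s<\frac{11}{40}$, we construct $f\in H^s(\R^n)$ such that $e^{\bi t(-\Delta)^{a/2}}f$ is unbounded almost everywhere as $t\to0$. Thus Carleson's exponent $\frac14$ is not the threshold for pointwise convergence for any of these equations. For $n\geq4$ we obtain divergence for $s<\frac13-\frac1{6(n-1)}$, for every homogeneous symbol of degree $a>1$ whose Hessian is nonsingular at some point. The proofs combine Poisson summation with lattice counting on osculating quadrics.
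\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

This paper is about \emph{Carleson's convergence problem} for dispersive equations. By a \emph{symbol of degree $a$} we mean a real-valued function $\vp\in C^\infty(\R^n\setminus\{0\})$ with $\vp(\lambda\xi)=\lambda^a\vp(\xi)$ for $\lambda>0$. We always assume $a>1$. Put
\begin{equation}
U_tf(x)=\int_{\R^n}\hat f(\xi)e^{2\pi\bi(x\cdot\xi+t\vp(\xi))}\dd\xi .
\end{equation}
The problem is to find the $s$ for which $U_tf\to f$ almost everywhere as $t\to0$, for all $f\in H^s(\R^n)$. The main example is $\vp(\xi)=|\xi|^a$. Up to a rescaling of time, $U_t$ is then the \emph{fractional Schr\"odinger propagator} $e^{\bi t(-\Delta)^{a/2}}$.

The case $a=2$ is understood. On the line, $s\geq\frac14$ is sufficient by Carleson \cite{Ca} and necessary by Dahlberg and Kenig \cite{DK}. The same exponent was long expected in all dimensions, until Bourgain \cite{Bo13} disproved this for $n\geq5$. He later showed that $s\geq\frac{n}{2(n+1)}$ is necessary \cite{Bo16}. Du, Guth and Li \cite{DGL} and Du and Zhang \cite{DZ} proved that $s>\frac{n}{2(n+1)}$ is sufficient, and the endpoint is the subject of the recent preprints \cite{OAI}.

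Much of the positive theory carries over to $|\xi|^a$. The threshold on the line is again $\frac14$ \cite{Sj87}, and $s>\frac12$ is sufficient in every dimension \cite{Sj87,Ve}. In the plane, $s>\frac38$ is sufficient by Miao, Yang and Zheng \cite{MYZ}, and $s>\frac13$ by Cho and Ko \cite{CK}. For radial data, $s\geq\frac14$ is enough in every dimension \cite{Sj95}.

The counterexamples have not carried over. They use the many lattice points of the paraboloid, and the graph of $|\xi|^a$ has no evident arithmetic structure. To our knowledge, $s\geq\frac14$ has remained the best necessary condition for every $a>1$ other than $2$, in every dimension, including the case $a=4$ of the bi-Laplacian. This leaves a basic question: is Carleson's exponent $\frac14$ the correct one for the fractional Schr\"odinger equation when $n\geq2$? We show that the answer is no for every $a>1$ and every $n\geq2$.

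\subsection{Main results}
We say that \emph{divergence occurs in $H^s$} if there are $f\in H^s(\R^n)\cap L^2(\R^n)$ and positive times $t_j\to0$ such that
\[
\limsup_{j\to\infty}|U_{t_j}f(x)|=\infty\qquad\text{for almost every }x\in\R^n .
\]
Only countably many times appear, so this does not depend on the choice of representatives of the functions $U_tf$. For comparison, we first record the known result for the paraboloid.

\begin{theorem}[Bourgain \cite{Bo16}]
Let $\vp(\xi)=|\xi|^2$ and $s<\frac n{2(n+1)}$. Then almost everywhere convergence fails for some $f\in H^s(\R^n)$.
\end{theorem}

Our main theorem covers all the other degrees.

\begin{theorem}\label{main}
Let $n\geq2$, $a>1$ and $a\neq2$. Let $\vp(\xi)=|\xi|^a$, or more generally let $\vp$ be a symbol of degree $a$ whose Hessian is positive definite on $\R^n\setminus\{0\}$. Then divergence occurs in $H^s$ for every
\[
s<\frac{11}{40}=\frac14+\frac1{40}.
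\]
\end{theorem}

We prove Theorem \ref{main} in \S\ref{planesec}. In \S\ref{highsec} we obtain larger exponents in higher dimensions, both for general symbols (Theorem \ref{highthm}) and for $|\xi|^a$ (Theorem \ref{radialthm}). Altogether, for $\vp(\xi)=|\xi|^a$ divergence occurs in $H^s$ whenever
\begin{equation}\label{table}
s<\begin{cases}
\frac{11}{40}, & n=2,\ a\neq2,\\[3pt]
\frac13-\frac1{6n}, & n\geq3,\ 1<a<2,\\[3pt]
\max\big\{\frac7{24},\ \frac13-\frac1{6(n-1)}\big\}, & n\geq3,\ a>2.
\end{cases}
\end{equation}
We do not determine the exact threshold, and we do not claim that these exponents are sharp.

\subsection{Summary of our approach}
Like Iosevich and Zhang \cite{IZ}, we count lattice points near a curved hypersurface. They use Poisson summation to show that, for a lattice weight in a ball of radius $R$, the weighted $L^2$ norm of the extension operator is governed by the number of dual lattice points within $R^{-1}$ of a translate of the hypersurface. They then bound this number for the sphere by showing that the points lie exactly on a nearby rational quadric.

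Our construction runs in the opposite direction. We first choose a quadric that stays within $R^{-1}$ of a small piece of the graph of $\vp$, and then choose a lattice for which that quadric is rational. A single wave packet gives the exponent $\frac14$. Placing packets at $R^\gamma$ lattice points gives $\frac14+\frac\gamma2$, provided that every $x$ sees the packets in phase at some time. The packets pass over $x$ during a time interval of length only $R^{1/2}$. Poisson summation turns the requirement on this interval into a Diophantine condition on the lattice.

This condition is what makes the problem delicate. On a parabola with parameter $k$, a lattice of step $h$ needs time $h^{-2}$ to bring the quadratic phases into agreement. So we need $h\geq R^{-1/4}$. But a general osculating parabola departs from the graph at order $k^4$, so it can only be used for $|k|\leq R^{-1/4}$. This leaves $O(1)$ lattice points and no gain. The main observation is that homogeneity always provides a parabola with one more order of contact. It can be used for $|k|\leq R^{-1/5}$ and carries about $R^{1/20}$ points.

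\subsection{Relation to earlier counterexamples}

\subsubsection{The paraboloid}
Lattice solutions of the Schr\"odinger equation appear in the work of Barcel\'o, Bennett, Carbery, Ruiz and Vilela \cite{BBCRV}. Bourgain \cite{Bo13} used lattice points on a sphere together with a well distributed linear flow, and Luc\`a and Rogers \cite{LR17} developed this ergodic approach. Combining a lattice with a Dahlberg--Kenig packet is the idea of \cite{Bo16}; see also \cite{LR19}. Proposition \ref{criterion} below is a version of these constructions that tolerates errors, and Theorem \ref{highthm} uses the spheres of \cite{Bo13} on a small cap.

\subsubsection{Polynomial symbols}
For $\xi_1^a+\dots+\xi_n^a$ with an integer $a\geq3$, An, Chu and Pierce \cite{ACP} proved that
\begin{equation}\label{acp}
s\geq\frac14+\frac{n-1}{4((a-1)n+1)}
\end{equation}
is necessary. Eceizabarrena and Ponce-Vanegas \cite{EP} and Chu and Pierce \cite{CP} treated larger classes of forms. These papers use exponential sums over finite fields, and they need some variable to be at least partly separated from the others. They do not apply to $|\xi|^a$. For non-elliptic polynomial symbols the threshold can be as large as $\frac12$; see \cite{RVV,Ch}.

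\subsubsection{Other weighted estimates}
Du \cite{Du} combined lattice points on spheres with wave packets in the study of Fourier decay of fractal measures. A transfer from the parabola to general hypersurfaces is used in the recent counterexample \cite{CGKOZZ} to the local Mizohata--Takeuchi conjecture. For our problem, ordinary osculation by a parabola is not enough, as explained above.

\section*{Notations}

We write $X\lesssim Y$ or $X=O(Y)$ if $|X|\leq CY$. The constant may depend on the symbol and on other fixed data, but never on the large parameter $R$. A subscript indicates an additional dependence. We use $|\cdot|$ for Euclidean length, Lebesgue measure and cardinality, and $\partial_\nu=\nu\cdot\nabla$.

\section{Proof of Theorem \ref{main}}\label{planesec}

We begin by describing the lattice configurations that we need.

\begin{definition}\label{rich}
Let $\gamma>0$. A symbol $\vp$ is \emph{$\gamma$-rich} if there are a point $\xi_0\neq0$, a vector $\nu$ with $\partial_\nu\vp(\xi_0)\neq0$ and an integer $r\geq1$ with the following property. For every large $R$ there are numbers $q_1,\dots,q_r\geq1$, a set
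\[
M\subset\Z^r\cap\prod_{i=1}^r[-q_i,q_i],\qquad |M|\gtrsim R^\gamma,
\]
and affine maps $\xi(\mu)=b+A\mu\in\R^n$ and $\tau(\mu)=\tau_*+\theta\cdot\mu\in\R$ such that:
\begin{enumerate}[(A)]
\item The points $\xi(\mu)$, $\mu\in M$, are $R^{-1/2}$-separated, and they tend to $\xi_0$ uniformly as $R\to\infty$.
\item Uniformly for $\mu\in M$,
\[
\vp(\xi(\mu))=\tau(\mu)+O(R^{-1}),\qquad
\partial_\nu\vp(\xi(\mu))=\partial_\nu\vp(\xi_0)+O(R^{-1/2}).
\]
\item For each fixed $L\geq1$ and all sufficiently large $R$, we have $|\ell\cdot\theta|>LR^{-1/2}$ for every nonzero $\ell\in\Z^r$ with $|\ell_i|\leq Lq_i$ for all $i$.
\end{enumerate}
\end{definition}

The first part of (B) says that the lattice points $(\xi(\mu),\tau(\mu))$ lie within $O(R^{-1})$ of the graph. The second part says that the corresponding waves have nearly the same velocity in the direction $\nu$. Theorem \ref{main} follows at once from the next two statements.

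\begin{lemma}\label{counting}
Every symbol as in Theorem \ref{main} is $\gamma$-rich for all $0<\gamma<\frac1{20}$.
\end{lemma}

\begin{proposition}\label{criterion}
If a symbol of degree $a>1$ is $\gamma$-rich, then divergence occurs in $H^s$ for every $s<\frac14+\frac\gamma2$.
\end{proposition}

We prove the proposition first. Condition (C) enters through the following standard form of Kronecker's theorem.

\begin{lemma}\label{poisson}
For $r\geq1$ and $c>0$ there is $L=L(r,c)\geq1$ with the following property. Let $q_1,\dots,q_r,W>0$ and $\theta\in\R^r$. Suppose that $|\ell\cdot\theta|>L/W$ for every nonzero $\ell\in\Z^r$ with $|\ell_i|\leq Lq_i$ for all $i$. Then for every $y\in\R^r$ there are $t\in(-cW,cW)$ and $z\in\Z^r$ such that
\[
|y_i+t\theta_i-z_i|<c/q_i,\qquad 1\leq i\leq r .
\]
\end{lemma}

\begin{proof}
Take a nonzero Schwartz function $\psi$ on $\R^{r+1}$ with $\hat\psi$ compactly supported. After dilating $\psi$, we may assume that $g(u)=(c^2-|u|^2)|\psi(u)|^2$ has positive integral. Choose $L\geq1$ so that $\hat g$ is supported in $[-L,L]^{r+1}$. Poisson summation in $z$ gives
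\begin{multline*}
\sum_{z\in\Z^r}\int_\R g\Big(q_1(y_1+t\theta_1-z_1),\dots,q_r(y_r+t\theta_r-z_r),\frac tW\Big)\dd t\\
=\frac W{q_1\cdots q_r}\sum_{\ell\in\Z^r}\hat g\Big(\frac{\ell_1}{q_1},\dots,\frac{\ell_r}{q_r},-W\ell\cdot\theta\Big)e^{2\pi\bi\ell\cdot y}.
\end{multline*}
By hypothesis only $\ell=0$ contributes, so both sides are positive. Hence $g$ is positive at one of the points on the left, and that point has length less than $c$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{criterion}]
We may assume $s\geq0$. Normalize $\nu$ so that $|\nu|=1$ and $v:=-\partial_\nu\vp(\xi_0)>0$.

\emph{Step 1: one scale.} Let
\[
B=\big\{\sigma\nu+\zeta:\ |\sigma|\leq\tfrac14R^{-1/2},\ \zeta\perp\nu,\ |\zeta|\leq R^{-1}\big\}.
\]
Then $|B|\gtrsim R^{\frac12-n}$. By (A), the sets $\xi(\mu)+B$, $\mu\in M$, are disjoint for large $R$. Define $F$ by
\[
\hat F=\frac1{|M||B|}\sum_{\mu\in M}1_{\xi(\mu)+B}.
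\]
Thus $\hat F\geq0$, $\int\hat F=1$ and
\begin{equation}\label{Fnorm}
\|F\|_2=(|M||B|)^{-1/2}\lesssim R^{\frac n2-\frac14-\frac\gamma2}.
\end{equation}
For $\eta=\xi(\mu)+\sigma\nu+\zeta$ in the support of $\hat F$, Taylor's formula and (B) give
\[
\vp(\eta)=\vp(\xi(\mu))+\sigma\,\partial_\nu\vp(\xi(\mu))+O(|\zeta|+\sigma^2)=\tau(\mu)-v\sigma+O(R^{-1}).
\]
Therefore
\begin{equation}\label{phase}
\begin{split}
x\cdot\eta+t\vp(\eta)={}&(x\cdot b+t\tau_*)+\mu\cdot(A^Tx+t\theta)\\
&+\sigma(x\cdot\nu-vt)+O\big((|x|+|t|)R^{-1}\big).
\end{split}
\end{equation}

Let $c>0$ be a small constant and put $\Omega=\{x:|x|\leq c,\ x\cdot\nu\geq c/2\}$. Given $x\in R\Omega$, let $t_0=x\cdot\nu/v$. By (C), for large $R$ we may apply Lemma \ref{poisson} with $W=R^{1/2}$ and $y=A^Tx+t_0\theta$. We obtain a time $t$ with $|t-t_0|<cR^{1/2}$ such that the $i$-th coordinate of $A^Tx+t\theta$ is within $c/q_i$ of an integer, for each $i$. For large $R$ we have $0<t\leq2cR/v$.

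Consider the right side of \eqref{phase} at this $(x,t)$. The first term does not depend on $\eta$. The second is within $rc$ of an integer. The last two are $O(c)$, with a constant independent of $c$. Fix $c$ so small that these errors add up to less than $\frac1{10}$. Then $|U_tF(x)|\geq\cos(\pi/5)>\frac12$.

Now put $F_R(x)=F(Rx)$. By homogeneity, $U_tF_R(x)=(U_{R^at}F)(Rx)$. Since $\Omega$ is compact and $U_tF_R$ is continuous, there is a finite set $\cT_R$ of positive times, all of size $O(R^{1-a})$, such that
\begin{equation}\label{onescale}
\max_{t\in\cT_R}|U_tF_R(x)|>\tfrac12\qquad\text{for all }x\in\Omega .
\end{equation}
Moreover $|U_tF_R|\leq1$ everywhere. The Fourier support of $F_R$ lies in a ball of radius $O(R)$, so \eqref{Fnorm} gives
\begin{equation}\label{Hsnorm}
\|F_R\|_{H^s}\lesssim R^{s-\frac14-\frac\gamma2}\longrightarrow0 .
\end{equation}

\emph{Step 2: summing over scales.} Let $y_1,y_2,\dots$ be dense in $\R^n$. Since $\Omega$ has nonempty interior, every point lies in infinitely many of the sets $y_j+\Omega$. By \eqref{Hsnorm} we can choose $R_j\to\infty$ inductively so that $f_j=8^jF_{R_j}(\cdot-y_j)$ satisfies
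\[
\|f_j\|_{H^s}\leq2^{-j}\Big(1+\sum_{i<j}|\cT_{R_i}|\Big)^{-1}.
\]
Then $f=\sum_jf_j$ belongs to $H^s$. Put
\[
g_j=\max_{t\in\cT_{R_j}}\Big|U_t\sum_{i>j}f_i\Big| .
\]
Each $U_t$ is unitary, so $\|g_j\|_2\leq|\cT_{R_j}|\sum_{i>j}\|f_i\|_2\leq2^{-j}$. Hence $g_j\to0$ almost everywhere. Also $\sum_{i<j}|U_tf_i|\leq8^j/7$. By \eqref{onescale},
\[
\max_{t\in\cT_{R_j}}|U_tf(x)|\geq\frac{8^j}2-\frac{8^j}7-g_j(x)\qquad\text{for almost every }x\in y_j+\Omega .
\]
Since $a>1$, the union of the sets $\cT_{R_j}$ can be listed as a sequence tending to $0$. Along this sequence $U_tf(x)$ is unbounded for almost every $x$.
\end{proof}

We turn to Lemma \ref{counting}. The next lemma produces lattice points from a parabola with high contact. We need the case $d=5$ now and the case $d=6$ in \S\ref{highsec}.

\begin{lemma}\label{parabola}
Let $d\in\{5,6\}$ and $\Gamma(k)=\xi_0+ku+k^2u'$, where $\xi_0\neq0$. Suppose that, as $k\to0$,
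\begin{align}
\vp(\Gamma(k))&=\tau_0+\tau_1k+\tau_2k^2+O(|k|^d),&&\tau_1\tau_2\neq0,\label{contact}\\
\partial_\nu\vp(\Gamma(k))&=\partial_\nu\vp(\xi_0)+O(|k|^3),&&\partial_\nu\vp(\xi_0)\neq0.\label{velocity}
\end{align}
Then $\vp$ is $\gamma$-rich for all $0<\gamma<\frac14-\frac1d$.
\end{lemma}

\begin{proof}
Put $\rho=R^{-1/d}$, $q=R^\gamma$ and $h=\rho/q$. The assumption on $\gamma$ gives $h^2R^{1/2}\to\infty$. It also gives $\rho q\to0$, since $\gamma<\frac1{12}$. Take $r=2$, $q_1=q$, $q_2=q^2$ and
\[
M=\{(j,j^2):j\in\Z,\ |j|\leq q\},
\]
\[
\xi(\mu)=\xi_0+h\mu_1u+h^2\mu_2u',\qquad\tau(\mu)=\tau_0+h\tau_1\mu_1+h^2\tau_2\mu_2 .
\]
For $\mu=(j,j^2)\in M$ we have $\xi(\mu)=\Gamma(hj)$ with $|hj|\leq\rho$. Since $\tau_1\neq0$, we have $u\neq0$, so these points are $\gtrsim h$ apart. This proves (A). Condition (B) holds because $\rho^d=R^{-1}$ and $\rho^3\leq R^{-1/2}$.

For (C), let $\ell\neq0$ with $|\ell_1|\leq Lq$ and $|\ell_2|\leq Lq^2$. If $\ell_1=0$, then $|\ell\cdot\theta|\geq|\tau_2|h^2$. If $\ell_1\neq0$, then
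\[
|\ell\cdot\theta|\geq h\big(|\tau_1|-L|\tau_2|\rho q\big)\geq\tfrac12|\tau_1|h
\]
for large $R$. Both bounds exceed $LR^{-1/2}$ when $R$ is large.
\end{proof}

\begin{proof}[Proof of Lemma \ref{counting}]
It suffices to find $\Gamma$ and $\nu$ satisfying \eqref{contact} with $d=5$ and \eqref{velocity}. We look for them in a two-dimensional subspace. The conditions then involve only the restriction of $\vp$ to that subspace, and they are invariant under linear changes of coordinates. So we may assume $n=2$. Write
\[
\kappa=a-1>0,\qquad\delta=a-2\neq0 .
\]

\emph{Step 1: the base point.} Euler's identity $\xi^T\nabla^2\vp(\xi)\,\xi=a\kappa\vp(\xi)$ shows that $\vp>0$ away from the origin. The function
\[
K=\vp^{-2\delta/a}\det\nabla^2\vp
\]
is smooth, positive and homogeneous of degree $0$. Let $\xi_0$ be a point where $K$ is minimal if $\delta>0$, and maximal if $\delta<0$. Scale it so that $\vp(\xi_0)=1/a$. Choose linear coordinates $(x,y)$ in which $\xi_0=(1,0)$, $\vp_y(\xi_0)=0$ and $\vp_{yy}(\xi_0)=1$. This only multiplies $K$ by a positive constant. Near $\xi_0$,
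\[
\vp(x,y)=x^a\Phi(y/x),\qquad\Phi(y)=\frac1a+\frac{y^2}2+b_3y^3+b_4y^4+O(|y|^5).
\]
Differentiating gives $\det\nabla^2\vp(1,y)=\kappa\big(a\Phi\Phi''-\kappa(\Phi')^2\big)$, and hence
\[
\frac{K(1,y)}{K(1,0)}=1+6b_3y+12\Big(b_4-\frac\delta8\Big)y^2+O(|y|^3).
\]
By the choice of $\xi_0$,
\begin{equation}\label{extremal}
b_3=0,\qquad\delta\Big(b_4-\frac\delta8\Big)\geq0 .
\end{equation}
So the partial derivatives of $\vp$ at $\xi_0$ of orders $1$ to $4$ all vanish, except possibly for
\begin{gather*}
\vp_x=1,\qquad\vp_{xx}=\kappa,\qquad\vp_{yy}=1,\qquad\vp_{xxx}=\kappa\delta,\qquad\vp_{xyy}=\delta,\\
\vp_{xxxx}=\kappa\delta(\delta-1),\qquad\vp_{xxyy}=\delta(\delta-1),\qquad\vp_{yyyy}=24b_4 .
\end{gather*}

\emph{Step 2: a family of parabolas.} Let $D_j$ be the $j$-th derivative of $\vp$ at $\xi_0$, viewed as a symmetric $j$-linear form. For $p>0$ put
\[
u=(p,1),\qquad\nu=(1,-\kappa p),\qquad Y=\kappa p^2 .
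\]
Then $D_1(u)=p$, $D_1(\nu)=1$, $D_2(u,\nu)=0$, and
\begin{gather*}
D_2(u,u)=1+Y,\qquad D_2(\nu,\nu)=\kappa(1+Y),\\
D_3(u,u,u)=\delta p(Y+3),\qquad D_3(u,u,\nu)=\delta(1-Y),\\
D_4(u,u,u,u)=\frac{\delta(\delta-1)}\kappa(Y^2+6Y)+24b_4 .
\end{gather*}
Let $\Gamma(k)=\xi_0+ku+k^2u'$, where
\[
u'=\alpha u+\beta\nu,\qquad\alpha=-\frac{D_3(u,u,u)}{6D_2(u,u)},\qquad\beta=-\frac{D_3(u,u,\nu)}{2D_2(\nu,\nu)} .
\]
The coefficients of $k$ and $k^2$ in $\partial_\nu\vp(\Gamma(k))$ are $D_2(u,\nu)$ and $D_2(u',\nu)+\frac12D_3(u,u,\nu)$. Both vanish, so \eqref{velocity} holds.

The coefficients of $k$ and $k^2$ in $\vp(\Gamma(k))$ are $\tau_1=p>0$ and
\[
\tau_2=\alpha p+\beta+\frac{1+Y}2=\frac{3+6\kappa Y+(2\kappa+1)Y^2}{6\kappa(1+Y)}>0 .
\]
The coefficient of $k^3$ is $D_2(u,u')+\frac16D_3(u,u,u)=0$.

\emph{Step 3: the extra order of contact.} The coefficient of $k^4$ in $\vp(\Gamma(k))$ is $\Lambda/24$, where
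\begin{align*}
\Lambda&=12D_2(u',u')+12D_3(u,u,u')+D_4(u,u,u,u)\\
&=D_4(u,u,u,u)-\frac{5D_3(u,u,u)^2}{3D_2(u,u)}-\frac{3D_3(u,u,\nu)^2}{D_2(\nu,\nu)}\\
&=24\Big(b_4-\frac\delta8\Big)+\delta\,\frac{9-9Y-3(6\kappa+1)Y^2-(2\kappa+1)Y^3}{3\kappa(1+Y)} .
\end{align*}
At $Y=0$, \eqref{extremal} gives $\delta\Lambda\geq3\delta^2/\kappa>0$. As $Y\to\infty$, we have $\delta\Lambda\to-\infty$. Hence $\Lambda=0$ for some $Y>0$. For the corresponding $p$, \eqref{contact} holds with $d=5$, and Lemma \ref{parabola} finishes the proof.
\end{proof}

\begin{remark}
For $\vp=|\xi|^a$ the function $K$ is constant and $b_4=\delta/8$. In this case $Y$ is the unique positive root of $(2a-1)Y^3+3(6a-5)Y^2+9Y=9$.
\end{remark}

\section{Higher dimensional results}\label{highsec}

Quadrics of higher dimension carry more lattice points. For $n\geq4$ this allows us to drop convexity and to use ordinary second order osculation.

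\begin{theorem}\label{highthm}
Let $n\geq4$, and let $\vp$ be a symbol of degree $a>1$ whose Hessian is nonsingular at some point. Then divergence occurs in $H^s$ for every
\[
s<\frac13-\frac1{6(n-1)} .
\]
\end{theorem}

\begin{remark}
This exponent does not depend on the degree. For the convex symbols $\xi_1^a+\dots+\xi_n^a$ with $a$ even, it is larger than \eqref{acp} whenever $a\geq6$ and $n\geq9$.
\end{remark}

We will check (C) using Liouville's inequality: for $m\geq2$,
\begin{equation}\label{liouville}
\Big|\sum_{i=1}^m\ell_i2^{(i-1)/m}\Big|\gtrsim_m|\ell|^{1-m},\qquad\ell\in\Z^m\setminus\{0\}.
\end{equation}
Indeed, the sum is a nonzero algebraic integer in a field of degree $m$, and each of its conjugates is $O_m(|\ell|)$.

\begin{proof}[Proof of Theorem \ref{highthm}]
Let $H$ be the Hessian at a point $\xi_0$ where it is nonsingular, viewed as a bilinear form. By Euler's identity, $\nabla\vp(\xi_0)\cdot y=H(\xi_0,y)/(a-1)$. Choose $\nu$ so that
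\[
H(\nu,\nu)\neq0,\qquad H(\xi_0,\nu)\neq0,\qquad H(\xi_0,\xi_0)H(\nu,\nu)\neq H(\xi_0,\nu)^2 .
\]
This is possible because each condition excludes the zero set of a nonzero polynomial. In particular $\partial_\nu\vp(\xi_0)\neq0$. The form $H$ is nondegenerate on the space $V=\{y:H(\nu,y)=0\}$, which has dimension $m=n-1$. Let $\xi_0'$ be the $H$-orthogonal projection of $\xi_0$ to $V$. The third condition says that $H(\xi_0',\xi_0')\neq0$.

Let $J(\mu,\mu)=\sum_{i=1}^m\pm\mu_i^2$ have the same signature as $H|_V$. The vectors $\big(r_i2^{(i-1)/m}\big)_{i=1}^m$ with nonzero rational $r_i$ are dense in $\R^m$. So some positive multiple $\omega$ of one of them satisfies $J(\omega,\omega)=H(\xi_0',\xi_0')$. By Witt's theorem there is an isometry $S:(\R^m,J)\to(V,H)$ with $S\omega=\xi_0'$. Then
\[
\nabla\vp(\xi_0)\cdot S\mu=\frac{J(\omega,\mu)}{a-1}.
\]
Clearing denominators in \eqref{liouville} gives $|J(\omega,\ell)|\gtrsim|\ell|^{1-m}$ for $\ell\in\Z^m\setminus\{0\}$.

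Fix $0<\lambda<\frac1{6m}$ and put $\rho=R^{-1/3}$, $q=R^\lambda$ and $h=\rho/q$. The form $J$ takes $O(q^2)$ values on $\Z^m\cap[-q,q]^m$. Hence, for some $N$, the set
\[
M=\{\mu\in\Z^m\cap[-q,q]^m:J(\mu,\mu)=N\}
\]
has $\gtrsim q^{m-2}$ elements. Take $r=m$, $q_i=q$ and
\[
\xi(\mu)=\xi_0+hS\mu,\qquad\tau(\mu)=\vp(\xi_0)+\frac{h^2N}2+\frac{h\,J(\omega,\mu)}{a-1}.
\]
Condition (A) holds because $\rho\to0$ and $hR^{1/2}\to\infty$. For $\mu\in M$, Taylor's formula and the identity $H(\nu,S\mu)=0$ give
\[
\vp(\xi(\mu))=\tau(\mu)+O(\rho^3),\qquad\partial_\nu\vp(\xi(\mu))=\partial_\nu\vp(\xi_0)+O(\rho^2).
\]
This proves (B). For $\ell$ as in (C),
\[
|\ell\cdot\theta|\gtrsim_Lhq^{1-m}=R^{-\frac13-m\lambda},
\]
and $\frac13+m\lambda<\frac12$. Thus $\vp$ is $(m-2)\lambda$-rich. Proposition \ref{criterion} now gives divergence for all $s<\frac14+\frac{m-2}{12m}=\frac13-\frac1{6m}$.
\end{proof}

For $|\xi|^a$ we can do somewhat better. When $a<2$, the graph is osculated along a sphere by a hyperboloid, and this hyperboloid contains paraboloids. When $a>2$, a third variable allows a parabola with contact of order $6$.

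\begin{theorem}\label{radialthm}
Let $n\geq3$ and $\vp(\xi)=|\xi|^a$.
\begin{enumerate}[(i)]
\item If $1<a<2$, divergence occurs in $H^s$ for every $s<\frac13-\frac1{6n}$.
\item If $a>2$, divergence occurs in $H^s$ for every $s<\frac7{24}$.
\end{enumerate}
\end{theorem}

\begin{proof}
Put $\sigma=2/a$ and $\nu=(1,0,\dots,0)$, so that $\partial_\nu\vp(\xi)=a|\xi|^{a-2}\xi_1$.

(i) Here $1<\sigma<2$. Define $c_1,c_2>0$ by
\[
c_1^2=\frac{\sigma^2-1}4,\qquad c_2^2=\frac{\sigma+1}2+\sqrt3\,c_1 .
\]
For small $y\in\R^{n-2}$, write $z=|y|^2$ and
\[
\Xi(y)=\Big(\frac{1+(\sigma-1)z}2,\ \frac{\sqrt3}2-c_1z,\ c_2y\Big).
\]
Then $|\Xi|^2=1+\sigma z+\binom\sigma2z^2=(1+z)^\sigma+O(z^3)$. It follows that $|\Xi|^{a-2}=(1+z)^{1-\sigma}+O(z^3)$ and
\begin{equation}\label{horo}
\vp(\Xi)=1+z+O(z^3),\qquad\partial_\nu\vp(\Xi)=\frac a2+O(z^2).
\end{equation}

Fix $0<\lambda<\frac1{6n}$ and put $q=R^\lambda$, $h=R^{-1/6}/q$ and $\omega=\big(2^{i/(n-1)}\big)_{i=1}^{n-2}$. Take $r=n-1$, $q_1=\dots=q_{n-2}=q$, $q_{n-1}=nq^2$ and
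\[
M=\{(j,|j|^2):j\in\Z^{n-2}\cap[-q,q]^{n-2}\}.
\]
To $\mu=(j,|j|^2)$ we attach $y=h(j+\omega/2)$. Both $y$ and
\[
z=h^2\big(|j|^2+\omega\cdot j+|\omega|^2/4\big)
\]
are given by affine functions of $\mu$. Hence so are $\xi(\mu)=\Xi(y)$ and $\tau(\mu)=1+z$, with $\theta=h^2(\omega,1)$. The points $\xi(\mu)$ are $\gtrsim h$ apart and tend to $\xi_0=\Xi(0)$, which gives (A). Since $z=O(R^{-1/3})$, condition (B) follows from \eqref{horo}.

Let $\ell=(\ell',\ell_{n-1})$ be as in (C). Either $|\omega\cdot\ell'+\ell_{n-1}|\geq1$, or $|\ell|\lesssim_Lq$ and we apply \eqref{liouville} with $m=n-1$. In both cases
\[
|\ell\cdot\theta|\gtrsim_Lh^2q^{2-n}=R^{-\frac13-n\lambda},
\]
so (C) holds. Thus $\vp$ is $(n-2)\lambda$-rich, and Proposition \ref{criterion} applies for all $s<\frac14+\frac{n-2}{12n}=\frac13-\frac1{6n}$.

(ii) Here $0<\sigma<1$. Let $T(k)=1+k+\beta k^2$, with $\beta$ to be chosen, and expand $T^\sigma=\sum_jc_jk^j$ near $k=0$. Then
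\begin{align*}
c_4&=\binom\sigma2\Big(\beta^2-(2-\sigma)\beta+\frac{(2-\sigma)(3-\sigma)}{12}\Big),\\
c_5&=\binom\sigma3\Big(3\beta^2-(3-\sigma)\beta+\frac{(3-\sigma)(4-\sigma)}{20}\Big).
\end{align*}
At $\beta=\frac{3-\sigma}6$ and $\beta=\frac{3-\sigma}4$, the quadratic in the formula for $c_5$ takes the values
\[
\frac{(3-\sigma)(2\sigma-3)}{60}<0\qquad\text{and}\qquad\frac{(3-\sigma)(1+\sigma)}{80}>0 .
\]
Choose $\beta$ between these two points so that $c_5=0$. At the same two points, the quadratic in the formula for $c_4$ takes the values
\[
\frac{(3-\sigma)(2\sigma-3)}{36}<0\qquad\text{and}\qquad\frac{(3-\sigma)(5\sigma-7)}{48}<0 .
\]
By convexity it is negative in between. Since $\binom\sigma2<0$, we get $c_4>0$. Also $\beta>\frac13$, so $T>0$ on $\R$.

Let $P=\sum_{j\leq4}c_jk^j=T^\sigma+O(k^6)$. The polynomial $TP'-\sigma T'P$ has degree at most $5$ and is $O(|k|^5)$ at the origin. It therefore equals $(4-2\sigma)\beta c_4k^5$, and so
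\[
(P/T^\sigma)'=(4-2\sigma)\beta c_4\,k^5\,T^{-\sigma-1}.
\]
Hence $P/T^\sigma$ is minimal at $k=0$, and $P\geq T^\sigma>0$ on $\R$.

Let $G$ be the Taylor polynomial of $T^{\sigma-1}$ of order $2$. Since $P$ is a positive quartic, $P-c^2G^2\geq0$ on $\R$ for some $c>0$. A nonnegative real polynomial is a sum of two squares, so $P-c^2G^2=G_2^2+G_3^2$ with real polynomials $G_2,G_3$ of degree at most $2$. The curve $\Gamma=(cG,G_2,G_3,0,\dots,0)$ satisfies $|\Gamma|^2=P$. Consequently
\[
\vp(\Gamma(k))=1+k+\beta k^2+O(k^6),\qquad\partial_\nu\vp(\Gamma(k))=ac+O(|k|^3).
\]
By Lemma \ref{parabola} with $d=6$, $\vp$ is $\gamma$-rich for all $0<\gamma<\frac1{12}$. Proposition \ref{criterion} completes the proof.
\end{proof}

\section{Further directions}

Let $s_n(a)$ be the infimum of the $s$ for which almost everywhere convergence holds in $H^s(\R^n)$ for the symbol $|\xi|^a$. Theorem \ref{main} and \cite{CK} give $\frac{11}{40}\leq s_2(a)\leq\frac13$.

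\begin{ques}
What is $s_2(a)$ for $a>1$, $a\neq2$? Does it depend on $a$?
\end{ques}

The exponents in \eqref{table} tend to $\frac13$ as $n\to\infty$, whereas $s_n(2)\to\frac12$. The reason is that our high dimensional configurations lie in a shell of width $R^{-1/3}$, which is the range in which a quadric of revolution approximates the graph to within $R^{-1}$.

\begin{ques}
Is $s_n(a)>\frac13$ for some $n$ and some $a>1$ other than $2$?
\end{ques}

Finally, Theorem \ref{highthm} needs only one point where the Hessian is nonsingular. The proof of Theorem \ref{main} needs more, because it uses an extremum of the function $K$.

\begin{ques}
Let $n=2$ or $3$, and let $\vp$ be a symbol of degree $a>1$ whose Hessian is nonsingular at some point. Does divergence always occur in $H^s$ for some $s>\frac14$?
\end{ques}

\end{document}
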